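\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\e}{e}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\norm}[1]{\| #1\|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The polynomial Sarnak conjecture for automatic sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
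\begin{abstract}
We prove that the M\"obius function is orthogonal to every automatic sequence sampled along a polynomial of any degree, as conjectured by Drmota and Rivat. Using the recent zero-free half-plane for Dirichlet $L$-functions, we also obtain a power saving. It holds for arbitrary products of such sequences, with no relation assumed between the bases, the polynomials or the shifts, and for automata whose transitions change from digit to digit.
\end{abstract}
\maketitle

\section{Introduction}

M\"ullner \cite{Mul} proved Sarnak's conjecture for all automatic sequences. In 2025, Drmota and Rivat \cite{DR} proposed the following strengthening.

\begin{conjecture}\label{conj}
If $a$ is a complex valued automatic sequence and $P$ is a polynomial with $P(\N)\subseteq\N_0$, then
\[ \sum_{n\le N}\mu(n)a(P(n))=o(N). \]
\end{conjecture}

This is not a case of Sarnak's conjecture, since already the Thue--Morse sequence along the squares is normal \cite{DMR19}. The corresponding conjecture for all minimal systems of zero entropy \cite{Eis} is false \cite{LS}.

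Let $S$ be the shift and let $X$ be the closure of $\{S^ra:r\ge0\}$. We call $(X,S)$ an \emph{automatic system} if $a$ is automatic. The closest earlier results are the following.
\begin{itemize}
\item Degree one:
\begin{itemize}
\item automatic systems are orthogonal to $\mu$ \cite{Mul}, and to bounded aperiodic multiplicative functions \cite{LM,ADM};
\item digit sums of primes in two coprime bases are treated in \cite{DMR20}.
\end{itemize}
\item The squares:
\begin{itemize}
\item Conjecture \ref{conj} holds for strongly $q$-multiplicative sequences of modulus one \cite{DMRS}, and there is a prime number theorem for them \cite{DR};
\item without the weight $\mu$, see \cite{MR} for digit sums and \cite{ADM} for automatic sequences.
\end{itemize}
\item Higher degree:
\begin{itemize}
\item without the weight $\mu$, see \cite{DMR11} for digit sums in large bases and \cite{Sp23} for the Thue--Morse sequence along the cubes.
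\end{itemize}
\end{itemize}

Our first result proves Conjecture \ref{conj}. The case $P(n)=n$ is the main theorem of \cite{Mul}.

\begin{theorem}\label{th:main}
Let $(X,S)$ be an automatic system, $f\in C(X,\C)$, and let $P$ be a polynomial with $P(\N)\subseteq\N_0$. Then, uniformly for $x\in X$,
\[ \sum_{n\le N}\mu(n)f(S^{P(n)}x)=o(N). \]
\end{theorem}

The second result uses the theorem of the preprint \cite{OAI} that no Dirichlet $L$-function vanishes for $\Re s>7/8$. We need only its standard consequence that, for some absolute $\theta<1$,
\begin{equation}\label{eq:ZF}
\sum_{n\le x,\ n\equiv b\bmod q}\mu(n)\ll q\,x^{\theta}\qquad\text{for all }x,q\ge1\text{ and all }b.
\end{equation}
The result concerns sequences of bounded \emph{width} (Definition \ref{def:width}). These are produced by automata with a bounded number of states whose transitions may depend on the position of the digit.

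\begin{theorem}\label{th:power}
Fix $R,d\ge1$, bases $k_1,\dots,k_s\ge2$, and polynomials $P_1,\dots,P_s$ of degree at most $d$ with $P_i(\N)\subseteq\N_0$. There is $c>0$ such that
\[ \sum_{n\le N}\mu(n)\e(p(n))\,a_1(P_1(n))\cdots a_s(P_s(n))\ll N^{1-c}, \]
uniformly for all sequences $a_i$ of width at most $R$ in base $k_i$ and all real polynomials $p$ of degree at most $d$.
\end{theorem}

\begin{corollary}\label{cor}
Let $(X_i,S)$ be automatic systems in arbitrary bases, let $f_i\in C(X_i,\C)$, and let $P_i$ be as above. Then, uniformly for $x_i\in X_i$,
\[ \sum_{n\le N}\mu(n)f_1(S^{P_1(n)}x_1)\cdots f_s(S^{P_s(n)}x_s)=o(N). \]
If the $f_i$ are locally constant, the sum is $O(N^{1-c})$ for some $c>0$.
\end{corollary}

\begin{remark}
Theorem \ref{th:main} does not use \eqref{eq:ZF}. Theorem \ref{th:power} and Corollary \ref{cor} use it only through Proposition \ref{pr:phase}. Such an input is necessary for Theorem \ref{th:power}, as the case $a_i=1$ implies a common zero-free half-plane. Our exponents are extremely small, and the implied constants are ineffective.
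\end{remark}

\begin{example}
Let $s_k$ be the sum of digits in base $k$. Uniformly in $r_1,r_2,r_3\ge0$,
\[ \sum_{n\le N}\mu(n)(-1)^{s_2(n^7+r_1)+s_2(3n^7+r_2)+s_6(n^7+n+r_3)}\ll N^{1-c}. \]
\end{example}

The main step is to bound such sums by a Gowers norm attached to one short block of digits. All other blocks are removed by the Cauchy--Schwarz inequality. Removing digits in this way goes back to Mauduit and Rivat \cite{MR}. Spiegelhofer \cite{Sp20} iterated it for linear polynomials and arrived at Gowers norms, and he reached the cubes by a preliminary linearization \cite{Sp23}. We treat every degree by giving each block its own variable and lowering the degree in that variable one unit at a time.

Section \ref{sec:width} contains a structure theorem for sequences of bounded width. In Section \ref{sec:red} we reduce the theorems to two estimates for $\mu$. These are derived in Section \ref{sec:mob} from a general theorem on removing digits, which is proved in Section \ref{sec:tech}.

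\subsection{Definitions}
We write $\e(x)=\exp(2\pi ix)$ and $[H]=\{1,\dots,\floor H\}$. For real $x$, $\norm x$ is the distance to $\Z$, and $\E$ denotes an average. The letter $c$ denotes positive constants that may change from line to line. For automatic sequences see \cite{AS}; we take automata that ignore leading zeros.

A \emph{block} in base $k$ is a pair $(A,B)$ of powers of $k$ with $1\le A<B$. Its \emph{size} is $B/A$. The digits of $y\in\Z$ in this block form the residue
\[ y[A,B]=\floor{y/A}\bmod B/A. \]

\begin{definition}\label{def:width}
Let $a:\N_0\to\C$ with $|a|\le1$. Two values $0\le v,v'<B/A$ of a block are \emph{interchangeable} if $a(z+Av+Bu)=a(z+Av'+Bu)$ for all $0\le z<A$ and $u\ge0$. We say that $a$ has \emph{width} at most $R$ if this relation has at most $R$ classes for every block. Functions on $\Z/K\Z$, with $K$ a power of $k$, are regarded as periodic sequences.
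\end{definition}

\begin{definition}
A \emph{grid} is a finite increasing sequence of powers of one base. Its \emph{cells} are the blocks formed by consecutive terms, and its \emph{mesh} is the largest size of a cell. Let $F_1,\dots,F_s$ be polynomials with integer coefficients and degree at most $d$, each equipped with a grid. A \emph{cell product} is a function
\[ f(x)=\e(p(x))\prod_{i\le s}\ \prod_{C\text{ cell of grid }i}\varphi_{i,C}(F_i(x)[C]), \]
where $p$ is a real polynomial of degree at most $d$ and the $\varphi_{i,C}$ are arbitrary functions bounded by $1$.
\end{definition}

The \emph{weight} of a linear combination is the sum of the absolute values of its coefficients. On $\Z/K\Z$ we use normalized $L^p$ norms, and we put $\hat\varphi(\xi)=\E_x\varphi(x)\e(-\xi x)$ and $\norm\varphi_\cA=\sum_\xi|\hat\varphi(\xi)|$, where $\xi\in K^{-1}\Z/\Z$. Summing geometric series gives the following fact.
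\begin{enumerate}
\item[(F)] For $\alpha\in\R$ and an interval $I$, the functions $\e(\alpha\floor{y/A})$ and $\mathbf 1_I(\{y/A\})$ of $y\in\Z$ are combinations of linear phases with weight $O(\log 2A)$.
\end{enumerate}

For a function $G$ of $t\ge2$ independent random variables, the box norm is given by
\[ \norm G_\square^{2^t}=\E\prod_{\omega\in\{0,1\}^t}\mathcal C^{|\omega|}G(x^\omega),\qquad x^\omega=(x_1^{\omega_1},\dots,x_t^{\omega_t}). \]
Here $x_j^0,x_j^1$ are independent copies of $x_j$ and $\mathcal C$ is complex conjugation. The Gowers norm $\norm\varphi_{U^t}$ is the box norm of $\varphi(x_1+\dots+x_t)$ for uniform $x_j\in\Z/K\Z$. It is nondecreasing in $t$. We use three standard facts.
\begin{enumerate}
\item[(G1)] $|\E\prod_\omega G_\omega(x^\omega)|\le\prod_\omega\norm{G_\omega}_\square$. Also $|\E\, Gb_1\cdots b_t|\le\norm G_\square$ if $|b_j|\le1$ and $b_j$ does not depend on $x_j$.
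\item[(G2)] If each $x_j$ takes every value in $\Z/K\Z$ with probability $O(1/K)$, then $\varphi(v+x_1+\dots+x_t)$ has box norm $O(\norm\varphi_{U^t})$.
\item[(G3)] If $|\varphi|\le1$ and $I$ is an interval, then $\norm{\varphi\mathbf 1_I}_{U^t}\ll\norm\varphi_{U^t}^{c}$, with constants depending only on $t$.
\end{enumerate}
For (G1) see \cite[Appendix B]{GT10}. For (G2), fix $x_j^0,x_j^1$. The average over the other variables is nonnegative, so the law of $x_j$ may be replaced by a larger measure. For (G3), smooth $\mathbf 1_I$ on a proportion $O(\eta)$ of the group so that its $\cA$-norm is $O(\eta^{-1/2})$, and optimize $\eta$.

\section{Sequences of bounded width}\label{sec:width}

This section proves the following decomposition, which is needed only for Theorem \ref{th:power}. It replaces the structure theorem of Byszewski, Konieczny and M\"ullner \cite{BKM} when the transitions depend on the position.

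\begin{theorem}\label{th:dec}
Let $k,R,t\ge2$ and $\varepsilon>0$. There is $c>0$ such that, for all large powers $K$ of $k$, every function on $\Z/K\Z$ of width at most $R$ is a sum $\varphi_0+\varphi_1+\varphi_2$ with
\[ \norm{\varphi_0}_\cA\le K^\varepsilon,\quad \norm{\varphi_1}_2\le K^{-c},\quad \norm{\varphi_2}_\infty\le K^\varepsilon,\quad \norm{\varphi_2}_\infty\norm{\varphi_2}_{U^t}\le K^{-c}. \]
\end{theorem}

\subsection{Closure properties}

\begin{lemma}\label{le:closure}
\begin{enumerate}[(a)]
\item An automatic sequence with $|a|\le1$ has finite width. The width of a product is at most the product of the widths.
\item If $a$ has width at most $R$ and $q\in\N$, then $a(qy+r)$ and $a(\floor{y/q})$ have width $O_{R,q}(1)$, uniformly in $r\ge0$.
\item If $a$ has width at most $R$, then so has the indicator function of each class of a block $(A,B)$, as a function modulo $B/A$.
\end{enumerate}
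\end{lemma}
\begin{proof}
(a) Words inducing the same map on the states are interchangeable. The second claim is clear.

(b) When $qy+r$ is computed, the carry entering a block lies in $\{0,\dots,q\}$. For a value of the block, record for each incoming carry the outgoing carry and the class of the resulting digits. Values with the same record are interchangeable. For $\floor{y/q}$, use the remainders of long division in place of carries.

(c) Exchanging interchangeable values of a sub-block preserves the class of the whole block.
\end{proof}

In particular, cut the digits of $x\in\Z/K\Z$ into $n$ blocks with values $v_1,\dots,v_n$. A function of width at most $R$ is then a combination, with weight at most $R^n$, of products $\chi_1(v_1)\cdots\chi_n(v_n)$ of indicator functions of width at most $R$.

\subsection{Large Fourier coefficients}
The large coefficients of all functions of a given width lie in one small set.

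\begin{lemma}\label{le:spec}
For $k,R$ and $\varepsilon>0$ there is $c>0$ with the following property. For every large power $K$ of $k$ there is a set $\Xi$ with $|\Xi|\le K^\varepsilon$ such that $|\hat\varphi(\xi)|\le K^{-c}$ whenever $\xi\notin\Xi$ and $\varphi$ has width at most $R$.
\end{lemma}
\begin{proof}
Fix a large power $\kappa>R$ of $k$ and put $n=\floor{\log_\kappa K}$. Grouping the values of each block $(\kappa^j,\kappa^{j+1})$ into classes $V$ gives
\[ |\hat\varphi(\xi)|\le\prod_{0\le j<n}\frac1\kappa\sum_V\Big|\sum_{v\in V}\e(\xi\kappa^jv)\Big|. \]
Each factor is at most $1$. Call $j$ bad if $\norm{q\kappa^j\xi}\ge1/\kappa$ for all $q\in[R]$. Two of the values $0,\dots,R$ lie in the same class, so a bad factor is at most $1-\kappa^{-3}$.

Let $\Xi$ consist of the $\xi$ with at most $\varepsilon n/2$ bad indices. The bound outside $\Xi$ follows. If $j$ is not bad, the digit $\floor{\kappa\{\kappa^j\xi\}}$ lies in a fixed set of size $O(R^2)$. Hence $|\Xi|\le O(R^2)^n\kappa^{\varepsilon n/2+1}\le K^\varepsilon$.
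\end{proof}

A \emph{dual function} of order $j$ and width $R$ is a function
\[ \psi(x)=\E_{h\in(\Z/K\Z)^j}\Phi_h(x),\qquad \Phi_h(x)=\prod_{\omega\in\{0,1\}^j\setminus\{0\}}\varphi_\omega(x+\omega\cdot h), \]
where all $\varphi_\omega$ have width at most $R$. The next argument is a simple form of degree lowering, in the spirit of \cite{PP}.

\begin{lemma}\label{le:dual}
For $k,j,R$ and $\varepsilon>0$ there is $c>0$ such that, for large $K$, every such $\psi$ satisfies $|\E\, g\psi|\le K^{-c}$ whenever $\norm g_2\le1$ and $\norm{\hat g}_\infty\le K^{-\varepsilon}$.
\end{lemma}
\begin{proof}
It suffices to show that $\E_h|\widehat{g\Phi_h}(\xi)|^2\le K^{-c_j}$ for all $\xi$, with some $c_j>0$. For $j=0$ this is the hypothesis.

For the inductive step write $\Phi_{(h,l)}(x)=\Phi_h(x)\Psi_h(x+l)$. The function $\Psi_h$ has bounded width by Lemma \ref{le:closure}. Parseval's identity in $l$ gives
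\[ \E_l|\widehat{g\Phi_{(h,l)}}(\xi)|^2=\sum_\zeta|\widehat{\Psi_h}(\zeta)|^2\,|\widehat{g\Phi_h}(\xi-\zeta)|^2. \]
Take $\Xi$ from Lemma \ref{le:spec} with $|\Xi|\le K^{c_j/2}$. It does not depend on $h$, so on average over $h$ the terms $\zeta\in\Xi$ contribute at most $K^{-c_j/2}$. The other terms contribute at most $K^{-c}\norm g_2^2$.
\end{proof}

\subsection{Proof of Theorem \ref{th:dec}}
We first obtain errors of constant size, by the usual energy argument (compare \cite{TTV}).

\begin{lemma}\label{le:weak}
Fix $k,R,t$ and $0<\delta,\varepsilon<1$. For large $K$ and every $\chi:\Z/K\Z\to[0,1]$ of width at most $R$, there is $\sigma=\sigma_0+\sigma_1$ with values in $[0,1]$ such that
\[ \norm{\chi-\sigma}_{U^t}\le\delta,\quad\norm{\sigma_0}_\cA\le K^\varepsilon,\quad\norm{\sigma_0}_2\le1,\quad\norm{\sigma_1}_2\le\delta. \]
\end{lemma}
\begin{proof}
Call a function tame if it is a combination of dual functions, with weight, orders and widths bounded independently of $K$. A product of dual functions is a dual function, so fixed polynomials in tame functions are tame. By Lemma \ref{le:closure}, a tame function is also a combination of functions of bounded width with bounded weight.

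Start with $\sigma=0$ and put $\delta_1=\delta^{2^t}$. Suppose that $g=\chi-\sigma$ has $\norm g_{U^t}>\delta$. Then $\psi(x)=\E_h\prod_{\omega\ne0}g(x+\omega\cdot h)$ is tame by multilinearity. Moreover $|\psi|\le1$ and $\E\, g\psi>\delta_1$, so
\[ \norm{g-\delta_1\psi}_2^2\le\norm g_2^2-\delta_1^2. \]
Choose a polynomial $\pi:[-1,2]\to[0,1]$ within $\delta_1^2/10$ of the nearest point map onto $[0,1]$. Replacing $\sigma$ by $\pi(\sigma+\delta_1\psi)$ lowers $\norm{\chi-\sigma}_2^2$ by at least $\delta_1^2/2$. After at most $2/\delta_1^2$ steps we have a tame $\sigma$ with $\norm{\chi-\sigma}_{U^t}\le\delta$.

Let $\sigma_0$ be the part of its Fourier series with coefficients larger than $K^{-\varepsilon}$ in modulus. Parseval's identity gives both bounds for $\sigma_0$. Lemma \ref{le:dual} gives $\norm{\sigma_1}_2^2=\E\,\overline{\sigma_1}\sigma\ll K^{-c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dec}]
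We choose a small $\delta$ and then a large power $\kappa$ of $k$. Write $K=K_1\cdots K_n$ with powers $K_i\in[\kappa,\kappa^2]$ of $k$, and let $v_1,\dots,v_n$ be the values of the corresponding blocks. For $f(x)=\prod f_i(v_i)$ we have $\norm f_2=\prod\norm{f_i}_2$. We claim that
\begin{equation}\label{eq:tensor}
\norm f_\cA\le\prod_iO(\log\kappa)\norm{f_i}_\cA,\qquad
\norm f_{U^t}\le\prod_iO_t(1)\norm{f_i}_{U^t}^{c_t},
\end{equation}
where the second bound assumes $|f_i|\le1$.

For the first bound put $\tilde f_i(\xi)=\E_{0\le v<K_i}f_i(v)\e(-\xi v)$, so that $\hat f(\xi)=\prod\tilde f_i(K_1\cdots K_{i-1}\xi)$. Adding $b/K_1$ to $\xi$ changes only the first factor. For every real $\xi$ we have $\sum_{b\bmod K_1}|\tilde f_1(\xi+b/K_1)|\ll\norm{f_1}_\cA\log K_1$. Now iterate.

For the second bound, expand $\norm f_{U^t}^{2^t}$. Fix all carries between the blocks in the $2^t$ sums $x_1^{\omega_1}+\dots+x_t^{\omega_t}$; there are $O_t(1)^n$ choices. The average then factors over the blocks. The $i$th factor is an average as in (G1) of translates of $f_i$, extended by zero outside $[0,K_i)$. It may be computed modulo $4tK_i$, where this extension is the periodic extension times the indicator of an interval. Thus (G1)--(G3) give the claim.

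Now expand the given function into products $\prod\chi_i(v_i)$. Write $\chi_i=\sigma_i+u_i$ and $\sigma_i=\sigma_{i,0}+\sigma_{i,1}$ by Lemma \ref{le:weak}. Multiply out $\prod(\sigma_i+u_i)$, and let $\varphi_2$ collect the terms with at least $\varepsilon n$ factors $u_i$. Then
\[ \norm{\varphi_2}_\infty\le(2R)^n,\qquad\norm{\varphi_2}_{U^t}\le O_t(R\delta^{c_t\varepsilon})^n. \]
In the remaining terms split each $\sigma_i$. Let $\varphi_1$ collect the terms with at least $\varepsilon n$ factors $\sigma_{i,1}$, and let $\varphi_0$ be the rest. Since $\norm{u_i}_\cA,\norm{\sigma_{i,1}}_\cA\le K_i^{1/2}\le\kappa$, we get
\[ \norm{\varphi_1}_2\le(3R\delta^\varepsilon)^n,\qquad\norm{\varphi_0}_\cA\le O(R\log\kappa)^nK^{3\varepsilon}. \]
For small $\delta$, both $\norm{\varphi_1}_2$ and $\norm{\varphi_2}_\infty\norm{\varphi_2}_{U^t}$ are at most $2^{-n}\le K^{-c}$. For large $\kappa$, the other two bounds hold with $4\varepsilon$ in place of $\varepsilon$.
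\end{proof}

\section{Reduction of Theorems \ref{th:main} and \ref{th:power}}\label{sec:red}

We deduce the results of the introduction from two propositions, which are proved in Section \ref{sec:mob}.

\begin{proposition}\label{pr:cell}
Fix $\varepsilon>0$ and bases $k_1,\dots,k_s$, any two of which are equal or multiplicatively independent. Fix $Q_1,\dots,Q_s\in\Z[x]$ of degree at most $d$, up to their constant terms, which may vary with $N$. There are $w,c>0$ and $t\ge2$ such that the following holds.

Give $Q_i$ a grid in base $k_i$, contained in $[1,N^{d+1}]$, with $O(1)$ cells and mesh at most $N^w$. Let $(A_0,B_0)$ be a cell of the first grid with
\[ N^{j+\varepsilon}\le B_0\le N^{j+1-\varepsilon} \]
for an integer $0\le j<\deg Q_1$. For each $i\ne1$ with $k_i=k_1$, assume one of the following:
\begin{itemize}
\item grid $i$ avoids $[B_0N^{-\varepsilon/2},B_0N^{\varepsilon/2}]$;
\item the parts of $Q_1$ and $Q_i$ of degree greater than $j$ are linearly independent.
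\end{itemize}
Then every cell product $f$ with the function $\varphi$ on this cell satisfies
\[ \E_{n\le N}\mu(n)f(n)\ll(\log N)^{O(1)}\norm\varphi_{U^t}^{1/2}+N^{-c}. \]
\end{proposition}

Here and below, implied constants may depend on the number of cells, but $w,c,t$ do not.

\begin{proposition}\label{pr:phase}
The bound \eqref{eq:ZF} implies $\E_{n\le N}\mu(n)\e(p(n))\ll N^{-c_*}$, uniformly for real polynomials $p$ of degree at most $d$, with $c_*=c_*(d)>0$.
\end{proposition}

We begin with a reduction common to both proofs. Let $(X,S)$ be generated by $a$. A continuous $f$ is a uniform limit of locally constant functions. For locally constant $f$, the sequence $b(y)=f(S^ya)$ is automatic. On any finite range of $y$ we have $f(S^yx)=b(y+r)$ for some $r\ge0$.

So Corollary \ref{cor} follows from Theorem \ref{th:power} and Lemma \ref{le:closure}. For Theorem \ref{th:main}, we must show for every automatic $a$ that
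\begin{equation}\label{eq:goal}
\sum_{n\le N}\mu(n)a(P(n)+r)=o(N)\qquad\text{uniformly in }r\ge0.
\end{equation}
We may assume that all polynomials are nonconstant. Replacing $a(y)$ by $a(\floor{y/q})$, we may also assume that they have integer coefficients.

\subsection{Proof of Theorem \ref{th:main}}
By \cite[Theorem C]{BKM}, after passing to a power of the base $k$, we have $a=a_{\rm str}+a_{\rm uni}$ with the following properties.
\begin{itemize}
\item For every $t$, the $U^t$ norm of $a_{\rm uni}$ on the interval $[0,K)$ is $O(K^{-c_t})$.
\item $a_{\rm str}$ is a function of a periodic sequence, a forward synchronizing automatic sequence and a backward synchronizing automatic sequence.
\end{itemize}
Both parts are therefore automatic. The second property provides $q\in\N$ and a word $\mathbf w$ such that $a_{\rm str}(y)=a_{\rm str}(y')$ whenever $y\equiv y'\bmod q$ and the expansions of $y,y'$ share both a prefix containing $\mathbf w$ and a suffix containing $\mathbf w$. We may assume that $\mathbf w$ begins with a nonzero digit, and that $|a_{\rm uni}|\le1$. Let $D\asymp N^{\deg P}$ be the least power of $k$ exceeding $\max_{n\le N}P(n)$.

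\emph{The uniform part.} Take $w,t$ from Proposition \ref{pr:cell} for $s=1$, $Q_1=P+r$, $j=0$ and $\varepsilon=1/4$. We may assume $w<1/4$. Choose a grid from $1$ to $D$ with cell sizes in $[N^{w/3},N^w]$, and add the cell $(D,kD)$. The digit of $P(n)+r$ in this last cell determines $\floor{(P(n)+r)/D}$, which takes at most two consecutive values.

Pick a cell $(A_0,B_0)$ with $N^{1/4}\le B_0\le N^{3/4}$, and let $K$ be its size. Fix the digit in the last cell and the classes of the remaining cells other than $(A_0,B_0)$. This writes $a_{\rm uni}(P(n)+r)$ as a sum of $O(1)$ cell products with
\[ \varphi(v)=a_{\rm uni}(z+A_0v+B_0u),\qquad 0\le v<K. \]
The prefix $u$ and the suffix $z$ can be replaced by words of bounded length inducing the same maps on the states. Thus $\varphi$ is the restriction of $a_{\rm uni}$ to a progression in $[0,O(K))$.

Restriction to a progression replaces a Gowers norm by at most a constant times a positive power of it \cite[Proposition 2.5]{BKM}. Cut $[0,K)$ into three intervals shorter than $K/2$, on which cubes in $\Z$ and in $\Z/K\Z$ agree. We obtain $\norm\varphi_{U^t}\ll K^{-c}$. By Proposition \ref{pr:cell}, the uniform part contributes $O(N^{1-c})$ to \eqref{eq:goal}.

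\emph{The structured part.} Fix a large $\lambda$. The proportion $\eta_\lambda$ of words of length $\lambda$ not containing $\mathbf w$ tends to $0$.

For each prime $\ell\mid k$, the polynomial $P$ locally multiplies $\ell$-adic distances by a nonzero constant, away from the finitely many zeros of $P'$. So the image under $P$ of Haar measure on $\prod_{\ell\mid k}\Z_\ell$ is absolutely continuous. Hence, for large $N$, the last $\lambda$ digits of $P(n)+r$ contain $\mathbf w$ for all but a proportion $o_{\lambda\to\infty}(1)$ of $n\le N$, uniformly in $r$.

Next, $\floor{(P(n)+r)k^\lambda/D}$ is constant on each of $O(k^\lambda)$ intervals covering $[N]$. Its values lie among $k^\lambda+1$ consecutive integers, of which at most $\eta_\lambda k^\lambda+1$ do not contain $\mathbf w$. For fixed $\delta>0$ and large $N$, each value is taken $O_\delta(N/k^\lambda)$ times with $n\ge\delta N$. So this prefix also contains $\mathbf w$ for all but a proportion $o_{\lambda\to\infty}(1)$ of $n$.

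Outside these two exceptional sets, $a_{\rm str}(P(n)+r)$ depends only on the interval and on $n\bmod qk^\lambda$. Since $\mu$ has mean zero on every progression, \eqref{eq:goal} follows by letting $N\to\infty$ and then $\lambda\to\infty$. \qed

\subsection{Proof of Theorem \ref{th:power}}
Passing to powers of the bases does not increase widths. So we may assume that any two bases are equal or multiplicatively independent.

\emph{Merging dependent digits.} Different polynomials can share digits, as $n^3$ and $n^3+n$ do. We first remove such repetitions. Let $D_{ij}$ be the least power of $k_i$ that is at least $N^j$. For $0\le j<\deg P_i$, write the part of $P_i$ of degree greater than $j$ as $q_{ij}Q_{ij}$, with $q_{ij}\in\N$ and $Q_{ij}$ primitive with positive leading coefficient. For $j=\deg P_i$ put $Q_{ij}=0$ and $q_{ij}=1$. The integers
\[ r_{ij}(n)=\floor{P_i(n)/D_{ij}}-q_{ij}\floor{Q_{ij}(n)/D_{ij}} \]
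are bounded for $n\le N$, and
\[ P_i(n)[D_{ij},D_{i,j+1}]=q_{ij}\cdot Q_{ij}(n)[D_{ij},D_{i,j+1}]+r_{ij}(n). \]
The value $a_i(P_i(n))$ is determined by the classes of these blocks for $j<\deg P_i$, together with $r_{i,\deg P_i}(n)$.

We detect the value of each $r_{ij}(n)$ by additive characters to a large fixed modulus. By (F), this costs a factor $(\log N)^{O(1)}$ and changes only the phase $p$. We then multiply together all factors with the same triple $(k_i,j,Q_{ij})$. After renumbering, it remains to treat
\[ f(n)=\e(p(n))\prod_{i\le s'}\psi_i(Q_i(n)[D_i,D_i']),\qquad D_i\asymp N^{j_i},\quad D_i'\asymp N^{j_i+1}. \]
Here the $\psi_i$ have bounded width by Lemma \ref{le:closure}, and the triples $(k_i,j_i,Q_i)$ are distinct. Each $Q_i$ is primitive, has positive leading coefficient, and is divisible by $x^{j_i+1}$.

\emph{Good cells.} Put $\varepsilon=\min(c_*,1)/(6s')$ and choose $w\le\varepsilon/2$ small. Give $Q_i$ a grid from $D_i$ to $D_i'$ with cell sizes in $[N^{w/3},N^w]$. Splitting into classes, we may assume that $f$ is a cell product whose factors have bounded width.

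Call a cell $(A,B)$ of grid $i$ \emph{good} if $N^{j_i+\varepsilon}\le B\le N^{j_i+1-\varepsilon}$. The sizes of the other cells have product at most $N^{3s'\varepsilon}\le N^{c_*/2}$. Proposition \ref{pr:cell} applies to each good cell, with common values of $t$ and $c$. Indeed, another index $i'$ with the same base satisfies its first alternative if $j_{i'}\ne j_i$, and its second if $j_{i'}=j_i$.

For a good cell, the leading coefficient of $Q_i/B$ lies between $N^{\varepsilon-\deg Q_i}$ and $O(N^{-\varepsilon})$. By Lemma \ref{le:weyl}(a) below and the Erd\H os--Tur\'an inequality, $(Q_i(n)/B)_{n\le N}$ has discrepancy $O(N^{-c})$. For small $w$ it follows that
\begin{equation}\label{eq:L1}
\E_{n\le N}|\varphi(Q_i(n)[A,B])|\ll\norm\varphi_1\qquad\text{for every function }\varphi.
\end{equation}

\emph{Replacing cells by characters.} Suppose that $g$ good cells carry functions of bounded width, and all other good cells carry additive characters. We prove by induction on $g$ that $\E_{n\le N}\mu(n)f(n)\ll N^{-\eta_g}$ for some $\eta_g>0$.

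Let $g=0$. Expand the factors on the remaining cells into characters and apply (F). Then $f$ is a combination of polynomial phases with weight $O(N^{c_*/2}(\log N)^{O(1)})$, and Proposition \ref{pr:phase} applies.

Let $g\ge1$. Apply Theorem \ref{th:dec} to one of the $g$ functions, on a cell of size $K\ge N^{w/3}$. Choose its exponent $\varepsilon'$ so that $K^{\varepsilon'}\le N^{\min(\eta_{g-1},c)/2}$, with $c$ from Proposition \ref{pr:cell}. The term $\varphi_0$ contributes $O(K^{\varepsilon'}N^{-\eta_{g-1}})$ by induction. The term $\varphi_1$ contributes $O(\norm{\varphi_1}_2)$ by \eqref{eq:L1}. By Proposition \ref{pr:cell}, applied to $\varphi_2/\norm{\varphi_2}_\infty$, the term $\varphi_2$ contributes
\[ \ll(\log N)^{O(1)}\big(\norm{\varphi_2}_\infty\norm{\varphi_2}_{U^t}\big)^{1/2}+K^{\varepsilon'}N^{-c}. \]
All three contributions save a power of $N$. As there are $O(1)$ good cells, the theorem follows. \qed

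\section{A M\"obius principle for cell products}\label{sec:mob}

Let $F_1,\dots,F_s$ be polynomials with grids, and let $(A_0,B_0)$ be a cell of the first grid. The family $\cT_M$ of \emph{test polynomials} consists of
\[ T=\frac{aF_1}{B_0}+\frac{bF_i}{B},\qquad a,b\in\Z,\quad1\le|a|\le M,\quad|b|\le M,\quad B\text{ in grid }i, \]
except that we omit the cases with $i=1$ and $a/B_0+b/B=0$. The following theorem is proved in Section \ref{sec:tech}.

\begin{theorem}\label{th:remove}
For $d,s\ge1$ and $\gamma>0$ there are $w,c>0$ and $t\ge2$ with the following property. Let $F_1,\dots,F_s\in\Z[x]$ have degree at most $d$. Give them grids in $[1,N^{d+1}]$ with $O(1)$ cells and mesh at most $N^w$. Let $H\ge M=N^\gamma$, and assume that
\begin{equation}\label{eq:generic}
\P_{n\in[H]}\big(\norm{T'(n)}<M/H\big)\le1/M\qquad\text{for all }T\in\cT_M.
\end{equation}
Then every cell product $f$ with the function $\varphi$ on $(A_0,B_0)$ satisfies
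\[ \E_{n\in[H]}f(n)\ll(\log N)^{O(1)}\norm\varphi_{U^t}+N^{-c}. \]
\end{theorem}

Condition \eqref{eq:generic} involves only two digit positions at a time. This is what makes it verifiable, although the values $F_i(n)$ have far more digits than $n$.

\subsection{Diophantine estimates}
We use Weyl's estimates in the form of \cite[Proposition 4.3 and Lemma 4.5]{GT12}.

\begin{lemma}\label{le:weyl}
There is $C=C(d)$ such that the following holds for $p(n)=\sum_{\nu\le d}\alpha_\nu n^\nu$ and $0<\delta\le1/2$.
\begin{enumerate}[(a)]
\item If $|\E_{n\in[H]}\e(p(n))|\ge\delta$, then some $q\in[\delta^{-C}]$ satisfies $\norm{q\alpha_\nu}\le\delta^{-C}H^{-\nu}$ for $1\le\nu\le d$.
\item Let $H\ge\delta^{-C}$ and $\eta\le\delta^C$. If $\norm{p(n)}\le\eta$ for at least $\delta H$ values $n\in[H]$, then some $q\in[\delta^{-C}]$ satisfies $\norm{q\alpha_\nu}\le\eta\delta^{-C}H^{-\nu}$ for $0\le\nu\le d$.
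\end{enumerate}
\end{lemma}

In (b), the case $\nu=0$ follows from the others by evaluating at one such $n$.

\begin{lemma}\label{le:two}
Let $LH\asymp N$, $H\gg N^{1/3}$ and $2\le\Delta\le N^{c}$, with $c=c(d)$ small. Let $\rho_\nu,\rho_\nu'\in\R$, and assume that $L\ge N^{1/3}$ or that all $\rho_\nu'$ vanish. Suppose that for at least $L/\Delta$ values $m\in[L]$ there is $q_m\in[\Delta]$ with
\[ \norm{q_m(\rho_\nu m^\nu+\rho_\nu')}\le\Delta H^{-\nu}\qquad(1\le\nu\le d). \]
Then some $q\in[\Delta^{O(1)}]$ satisfies $\norm{q\rho_\nu}\le\Delta^{O(1)}N^{-\nu}$ for $1\le\nu\le d$.
\end{lemma}
\begin{proof}
One value of $q_m$ occurs at least $L/\Delta^2$ times. If $L\ge\Delta^{2C}$, apply Lemma \ref{le:weyl}(b) in the variable $m$ for each $\nu$, and multiply the resulting denominators. Otherwise all $\rho_\nu'$ vanish, and $q=q_mm^d$ works for any admissible $m$.
\end{proof}

For different bases we use the following case of Ridout's theorem \cite{Rid}. Fix a finite set of primes and $\delta>0$, and let $u^*$ be the part of $u$ coprime to these primes. For distinct coprime $u,v\in\N$,
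\begin{equation}\label{eq:ridout}
|u-v|\gg\max(u,v)^{1-\delta}/(u^*v^*).
\end{equation}

\begin{lemma}\label{le:bases}
Let $k,l\ge2$ be equal or multiplicatively independent, and let $\varepsilon>0$. There is $\eta>0$ such that the following holds for all large powers $B_0$ of $k$ and all powers $B$ of $l$. If $a\ne0$ and $b$ are integers with $|a|,|b|\le B_0^\eta$ and $\norm{a/B_0+b/B}\le B_0^{-1-\varepsilon}$, then $k=l$ and $a/B_0+b/B=0$.
\end{lemma}
\begin{proof}
If $B\le B_0^{1/2}$, then $\norm{a/B_0+b/B}\ge1/B_0$, whether or not $B$ divides $b$. So $B>B_0^{1/2}$ and $|a/B_0+b/B|<1/2$.

Write $-bB_0/(aB)=u/v$ in lowest terms. Then $|1-u/v|\le B_0^{-\varepsilon}$ and $u\le B_0^2$. For the primes dividing $kl$ we have $u^*v^*\le B_0^{2\eta}$. For small $\eta$ and $\delta$, this contradicts \eqref{eq:ridout} unless $u=v$, that is, $aB=-bB_0$.

If $k$ and $l$ are independent, there are two primes at which their valuation vectors are linearly independent. Comparing valuations there gives $\log B_0\ll\log|ab|$, which is impossible for small $\eta$.
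\end{proof}

\subsection{Proof of Propositions \ref{pr:cell} and \ref{pr:phase}}
Let $|f|\le1$. Vaughan's identity \cite[Section 13.4]{IK} gives
\[ \sum_{n\le N}\mu(n)f(n)=\sum_{m\le N^{2/3}}\alpha_m\sum_{n\le N/m}f(mn)+\sum_{\substack{m,n>N^{1/3}\\mn\le N}}\mu(m)\beta_nf(mn)+O(N^{1/3}), \]
with $\alpha_m,\beta_n$ bounded by the divisor function. Split $m$ into ranges $(L/2,L]$ and apply the Cauchy--Schwarz inequality to remove these coefficients. We obtain, for some $1\le L\le2N^{2/3}$ and $H=\lceil2N/L\rceil$,
\begin{equation}\label{eq:vaughan}
\E_{n\le N}\mu(n)f(n)\ll N^{-2/3}+(\log N)^{O(1)}\Big(\E_{m,m'\in[L]}\max_{H'\le H}\Big|\frac1H\sum_{n\le H'}g_{m,m'}(n)\Big|\Big)^{1/2}.
\end{equation}
Here either $g_{m,m'}(n)=f(mn)$ (type I), or $L\ge N^{1/3}$ and $g_{m,m'}(n)=f(mn)\overline{f(m'n)}$ (type II).

\begin{proof}[Proof of Proposition \ref{pr:cell}]
The sum over $n\le H'$ can be completed to $[H]$ at the cost of a linear phase and a factor $O(\log N)$. The summand is then a cell product for $F_i(n)=Q_i(mn)$, together with $F_{s+i}(n)=Q_i(m'n)$ in type II.

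Let $M=N^\gamma$ with $\gamma$ small. There are $O(M^2)$ choices of $(a,b,i,B)$. By Theorem \ref{th:remove}, it suffices to show that, for each choice, \eqref{eq:generic} fails for a proportion at most $M^{-3}$ of the pairs $(m,m')$.

Suppose otherwise, and fix $m'$ such that it fails for at least $LM^{-3}$ values of $m$. Let $q_{i,\nu}$ be the coefficients of $Q_i$. The coefficient of $n^\nu$ in $T$ is $\rho_\nu m^\nu+\rho_\nu'$, where $\rho'_\nu$ does not depend on $m$. For $i\le s$ we have
\[ \rho_\nu=aq_{1,\nu}/B_0+bq_{i,\nu}/B,\qquad\rho_\nu'=0, \]
and for $i>s$ we have $\rho_\nu=aq_{1,\nu}/B_0$. Apply Lemma \ref{le:weyl}(b) to $T'$ with $\eta=M/H$, and then Lemma \ref{le:two}. We find $q\le M^{O(1)}$ with
\begin{equation}\label{eq:major}
\norm{q\rho_\nu}\le M^{O(1)}N^{-\nu}\le M^{O(1)}N^{-\varepsilon}/B_0\qquad(\nu>j).
\end{equation}

Take $\nu=\deg Q_1$. For small $\gamma$, Lemma \ref{le:bases} applies with exponent $\varepsilon/(2d)$ and gives $\rho_\nu=0$. It follows that $i\le s$, $k_i=k_1$ and $1/M\ll B/B_0\ll M$. The case $i=1$ is excluded by the definition of $\cT_M$.

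For every $\nu>j$, the number $q\rho_\nu$ now has absolute value less than $1/2$ and denominator $O(MB_0)$. So \eqref{eq:major} forces $\rho_\nu=0$ for all $\nu>j$. Both alternatives in the proposition fail for $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:phase}]
Let $p(n)=\sum\rho_\nu n^\nu$, and suppose that the average exceeds $N^{-\eta}$ in modulus, with $\eta$ small and $N$ large. By \eqref{eq:vaughan}, for some $m'$ and at least $N^{-O(\eta)}L$ values of $m$, an inner sum is at least $N^{-O(\eta)}H$ in modulus.

Apply Lemma \ref{le:weyl}(a), and then Lemma \ref{le:two} with $\rho'_\nu=0$ or $\rho_\nu'=-\rho_\nu m'^\nu$. We get $q\le N^{O(\eta)}$ with $\norm{q\rho_\nu}\le N^{O(\eta)-\nu}$ for $\nu\ge1$. Thus $\e(p(n))$ is a $q$-periodic function times a function of total variation at most $N^{O(\eta)}$ on $[1,N]$. Partial summation and \eqref{eq:ZF} bound the average by $N^{\theta-1+O(\eta)}$, a contradiction.
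\end{proof}

\section{Technical results}\label{sec:tech}

It remains to prove Theorem \ref{th:remove}. A quantity is \emph{negligible} if it is $O(N^{-c})$. A \emph{small power} of $M$ is a number $\floor{M^\delta}$, where the constant $\delta>0$ is small enough in terms of the earlier choices. The exponent $w$ is chosen last, so the mesh is smaller than any required power of the other parameters.

Call $\xi\in\R$ \emph{$(M,H)$-free} if $\norm{q\xi}\ge M/H$ for all $q\in[M]$. Lemma \ref{le:weyl}(a) and the Erd\H os--Tur\'an inequality give the following fact.
\begin{enumerate}
\item[(W)] If $p$ has degree at most $d$ and its linear coefficient is $(M,H)$-free, then $(p(n))_{n\in[H]}$ has discrepancy $O(M^{-c})$ modulo $1$.
\end{enumerate}
Nothing is assumed here about the other coefficients.

\subsection{Choice of multipliers}

\begin{lemma}\label{le:bohr}
Fix $D,\kappa\ge1$. Let $X\ge M_1$, let $L\ge2$ be a small power of $M_1$, and let $\alpha\in\R^\kappa$. There is a random $u\in[X]$ with $\norm{u^D\alpha_i}\le L^{-2}$ for all $i$, such that
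\[ \P(\norm{u\xi}\le\eta)\ll\eta+1/L\qquad(\eta>0) \]
for every $\xi$ satisfying the following condition:
\begin{itemize}
\item if $D\ge2$, then $\xi$ is $(M_1,X)$-free;
\item if $D=1$, then $\norm{q\xi+b\cdot\alpha}\ge M_1/X$ for all $q\in[M_1]$ and $b\in\Z^\kappa$ with $|b|_\infty\le M_1$.
\end{itemize}
\end{lemma}
\begin{proof}
We recall the classical fact (see \cite{Sch}) that for every $\alpha$ and $\delta\le1/2$, some $u\le\delta^{-O(1)}$ has $\norm{u^D\alpha_i}\le\delta$ for all $i$. For $\kappa=1$, take $H$ to be a large power of $1/\delta$. If no $u\in[H]$ works, the Erd\H os--Tur\'an inequality and Lemma \ref{le:weyl}(a) give $q\le\delta^{-O(1)}$ with $\norm{q\alpha}\le\delta^{-O(1)}H^{-D}$, and $u=q$ works. For larger $\kappa$, choose $u_1$ for $\alpha_1$ with a large power of $\delta$ as accuracy, and apply induction to the remaining numbers $u_1^D\alpha_i$.

Let $U=L^{O(1)}$ be this bound for $\delta=L^{-2}/2$. Apply it to $v^D\alpha$ for each $v\le X/U$. Every product $uv$ arises at most $U$ times, so there are $\gg X/U^2$ solutions in $[X]$. Hence the function
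\[ \psi(\vartheta)=\prod_i\max(0,1-L^2\norm{\vartheta_i}) \]
satisfies $\E_{u\in[X]}\psi(u^D\alpha)\gg U^{-2}$. We choose $u$ with probability proportional to $\psi(u^D\alpha)$.

The Fourier coefficients of $\psi$ are nonnegative and sum to $1$. Those with $|b|_\infty>M_1$ sum to $O(L^2/M_1)$. For the other $b$ and for $q\in[L]$,
\[ \E_{u\in[X]}\e\big((b\cdot\alpha)u^D+q\xi u\big)\ll M_1^{-c}. \]
This follows from (W) if $D\ge2$, and by summing a geometric series if $D=1$. So our random $u$ satisfies $\E\e(q\xi u)\ll U^2M_1^{-c}\le L^{-2}$. The Erd\H os--Tur\'an inequality completes the proof.
\end{proof}

\subsection{Lowering the degree on a block}
We keep the grids fixed and allow the polynomials to have several variables. A \emph{system} $(F,H,M)$ consists of integer polynomials $F_1,\dots,F_s$ of degree at most $d$ in $\tau$ variables, and numbers $H\ge M\ge N^c$. The variable $x_j$ is \emph{strong} if
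\[ \P_{x\in[H]^\tau}\big(\norm{\partial_jT(x)}<M/H\big)\le1/M \]
for all $T\in\cT_M$. It is \emph{weak} if this holds at least for the $T$ with $b=0$. Both properties persist when $M$ is decreased.

From now on, a block of $F_i$ has both endpoints in grid $i$. A coefficient of $F_i$ is \emph{invisible} on the block $(A,B)$ if it is within $AH^{-d-1}$ of a multiple of $B$. The block has \emph{degree at most $D$ in $x_j$} if the coefficients of all monomials divisible by $x_j^{D+1}$ are invisible on it. It is \emph{linear} if all coefficients of total degree at least $2$ are invisible on it. Sub-blocks inherit these properties.

\begin{lemma}\label{le:step}
Let $(F,H,M)$ be a system in $\tau=O(1)$ variables, with $x_1$ strong. Let $(A,B)$ be a block of $F_i$ of degree at most $D$ in $x_1$, where $1\le D\le d$. If $D=1$ and $i=1$, assume that $[A,B]$ avoids $[B_0/M,B_0M]$.

There are small powers $L,H',M'$ of $M$, with exponents depending only on $d$ and $\tau$, such that the following holds. For every subdivision of $(A,B)$ into $r=O(1)$ blocks $(A_l,B_l)$ of size at most $L$, there is a random integer affine map $\Psi:\Z^{\tau+r}\to\Z^\tau$ with these properties.
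\begin{enumerate}[(a)]
\item For uniform $x'\in[H']^{\tau+r}$, the point $\Psi(x')$ is uniform on $[H]^\tau$ up to a negligible error in total variation.
\item In the system $(F\circ\Psi,H',M')$, all degree bounds in the old variables persist, and linear blocks remain linear. The block $(A_l,B_l)$ has degree at most $D-1$ in $x'_{\tau+l}$.
\item Except with negligible probability, each strong or weak old variable remains so. The new variables are strong if $D\ge2$, and weak if $D=1$.
\end{enumerate}
The same holds if the old variable $x_1'$ is omitted.
\end{lemma}
\begin{proof}
Choose $X,M_1,L,H',M'$ in this order, with $X$ a small power of $M$ and each of the others a small power of its predecessor. Put $V=\lceil H/\sqrt M\rceil$. Take $z\in[H]^\tau$, $m\in[V]$ and $y\in[X^2]$ uniformly and independently, and expand
\begin{equation}\label{eq:taylor}
F_i(z+mh)=\sum_\nu m^{|\nu|}c_\nu(z)h^\nu,
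\end{equation}
where $\nu$ runs over multi-indices. Given $z$ and $m$, choose $u_l\in[X]$ by Lemma \ref{le:bohr} for the vector
\[ \alpha=\big(m^{|\nu|}c_\nu(z)/B_l\big)_{\nu_1=D,\ |\nu|\le d}, \]
independently of $y$ and of the other $u_{l'}$. Define
\[ \Psi(x')=z+mh,\qquad h=\Big(y+x_1'+\sum_{l\le r}u_lx'_{\tau+l},\ x_2',\dots,x_\tau'\Big). \]
The argument below is unchanged if $x_1'$ is deleted.

(a) The shift of $y$ in the first coordinate is $O(XH')$. So, at a cost $O(H'/X)$ in total variation, we may assume that $h$ is uniform on $[X^2]\times[H']^{\tau-1}$ and independent of $z,m,u_1,\dots,u_r$. We use this in (c) as well. Then $mh=O(HX^2/\sqrt M)$ is a negligible shift of the uniform point $z$.

(b) All entries of $\Psi$ are $O(H)$. So each new coefficient is an integer combination of old ones with multipliers $O(H^d)$. On a block $(A',B')$, the invisible old coefficients therefore contribute $O(A'/H)$ modulo $B'$, which is far below $A'H'^{-d-1}$. The substitution raises neither the total degree of a monomial nor its degree in an old variable. This proves the first assertion.

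Now consider the monomials divisible by $(x'_{\tau+l})^D$. The terms of \eqref{eq:taylor} with $\nu_1<D$ produce none of them. The terms with $\nu_1>D$ involve only invisible old coefficients. A term with $\nu_1=D$ produces exactly one such monomial, with coefficient $u_l^Dm^{|\nu|}c_\nu(z)$. This is within $B_l/L^2\le A_l/L$ of a multiple of $B_l$, which proves the second assertion.

(c) Let $T\in\cT_{\sqrt M}$, and let $x_j$ be strong, or let $x_j$ be weak and $b=0$. Apply the hypothesis to $qT$ for $q\le\sqrt M$. It shows that $\partial_jT(z)$ is $(\sqrt M,V)$-free, except with probability at most $M^{-1/2}$. By (W), any polynomial $p_z(m)$ of degree at most $d$ with linear coefficient $\partial_jT(z)$ satisfies
\begin{equation}\label{eq:anti}
\P_{z,m}(\norm{p_z(m)}\le\eta)\ll\eta+1/X.
\end{equation}

We claim that, for each variable $x'_j$ and each $T\in\cT_{M'}$ required for it in (c),
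\begin{equation}\label{eq:claim}
\P_{\Psi,x'}\big(\norm{\partial_j(T\circ\Psi)(x')}<M'/H'\big)\ll M'/H'.
\end{equation}
There are $O(M'^2)$ such conditions. By Markov's inequality, (c) then fails with probability $O(M'^4/H')$, which is negligible.

For an old variable the derivative is $m\,\partial_jT(z+mh)$. For fixed $h$ this is a polynomial in $m$ with linear coefficient $\partial_jT(z)$. So \eqref{eq:anti} gives \eqref{eq:claim}.

For the new variable $x'_{\tau+l}$ the derivative is $u_l\xi$, where $\xi=m\,\partial_1T(z+mh)$. We condition on $z,m,h$. By Lemma \ref{le:bohr}, it suffices to show that its hypothesis on $\xi$ fails with probability $O(1/M_1)$. If $D\ge2$, apply \eqref{eq:anti} to $q\xi$ for each $q\le M_1$. The probability of failure is $O(M_1^2/X)$.

If $D=1$, we need only consider $T=aF_1/B_0$. The coordinate of $\alpha$ with $\nu=(1,0,\dots,0)$ is $m\,\partial_1F_i(z)/B_l$. Every other coordinate is a monomial of degree at least $2$ in $m$. So $q\xi+b\cdot\alpha$ is a polynomial in $m$ with linear coefficient
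\[ \partial_1\Big(\frac{qaF_1}{B_0}+\frac{b'F_i}{B_l}\Big)(z), \]
where $b'$ is one coordinate of $b$. The polynomial in brackets lies in $\cT_{\sqrt M}$; for $i=1$ this uses the assumption on $[A,B]$. If $\alpha$ has $\kappa$ coordinates, \eqref{eq:anti} bounds the probability of failure by $O(M_1^{\kappa+2}/X)\ll1/M_1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:remove}}
Put $K=B_0/A_0$. We may assume $K\ge4$, since otherwise $\norm\varphi_\infty\ll\norm\varphi_{U^t}$. By \eqref{eq:generic}, we start from a system with one strong variable. Each use of Lemma \ref{le:step} bounds the mean of $f$, up to a negligible error, by the mean of $f\circ\Psi$ for some $\Psi$ satisfying (b) and (c). After each use we again write $(F,H,M)$ for the system.

\emph{Step 1: a linear neighbourhood of $(A_0,B_0)$.} Let $Z=(A_Z,B_Z)$ be the largest block of $F_1$ inside $[B_0N^{-\zeta},B_0N^\zeta]$. Apply Lemma \ref{le:step} to $Z$ with $D=d,d-1,\dots,2$, omitting the old variable each time. If the constant $\zeta>0$ is small, we can always take $r=1$. We reach a system with a single strong variable, which we call $x_0$, in which $Z$ is linear. Decrease $M$ so that $M\le N^{\zeta/3}$.

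\emph{Step 2: the cells outside $Z$.} These cells form at most $s+1$ blocks, each trivially of degree at most $d$ in $x_0$. Those belonging to $F_1$ avoid $[B_0/M,B_0M]$. Apply Lemma \ref{le:step} to each block in turn, now keeping the old variables. Every resulting block has degree at most $d-1$ in its own variable, and that variable is strong if $d\ge2$. Apply the lemma to each of these blocks and its variable in turn, and continue for $d$ rounds.

Since the mesh is at most $L^{1/2}$, each application needs only $O(1+\log N/\log L)$ sub-blocks. By induction, the number of applications is bounded, and all exponents are bounded below, in terms of $d,s,\gamma$ alone. In particular, $w$ can be chosen afterwards.

We arrive at variables $x_0,x_1,\dots,x_\tau$, all weak, with $x_0$ strong. The block $Z$ is still linear. Every cell outside $Z$ has degree $0$ in one of $x_1,\dots,x_\tau$.

\emph{Step 3: the other cells of $Z$.} Let $c_j$ be the coefficient of $x_j$ in $F_1$. For integer points $x=O(H)$, linearity gives
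\begin{equation}\label{eq:linear}
F_1(x)\equiv F_1(0)+\sum_jc_jx_j+O(A_Z/H),\qquad\partial_jF_1(x)\equiv c_j+O(A_Z/H^2)
\end{equation}
modulo $B_Z$. Hence each $c_j/B_0$ is $(M/2,H)$-free. As $x_0$ is strong, we also have
\begin{equation}\label{eq:c0}
\norm{(a/B_0+b/B)c_0}\ge M/(2H)
\end{equation}
for grid points $B\in[A_Z,B_Z]$, whenever $1\le|a|\le M$, $|b|\le M$ and $a/B_0+b/B\ne0$.

Put $X=\lceil H/\sqrt M\rceil$. Choose successive small powers $M_2,M_1,L,H',M'$, starting from $M$. Let $Z'=(A',B')$ be the largest sub-block of $Z$ inside $[B_0/M_2,B_0M_2]$.

Divide the part of $Z$ outside $Z'$ into $O(1)$ blocks $(A_l,B_l)$ of size at most $L$. Each ratio $B_l/B_0$ is at least $M_2^{1/2}$ or at most $M_2^{-1/2}$. By \eqref{eq:c0}, Lemma \ref{le:bohr} applies with $D=1$, $\alpha=c_0/B_l$ and $\xi=ac_0/B_0$, for every $a\in[M']$. A union bound over $a$ gives $u_l\in[X]$ such that
\begin{equation}\label{eq:ul}
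\norm{u_lc_0/B_l}\le L^{-2}\qquad\text{and}\qquad u_lc_0/B_0\text{ is }(M',H')\text{-free}.
\end{equation}

Since $\norm{qc_0/B'}\ge\norm{qc_0/B_0}/M_2$, the number $c_0/B'$ is $(M^{1/4},X)$-free. Also $A'/(KB')\ge M_2^{-3}$. So (W) gives $v\in[X]$ with
\begin{equation}\label{eq:v}
vc_0\equiv A_0+E\pmod{B'},\qquad|E|\le A'/K.
\end{equation}
Now replace $x_0$ by
\[ x_0+\sum_lu_ly_l+v(z_0+\dots+z_d),\qquad y_l\in[H'],\quad z_j\in[K/4]. \]
This shift is $O(HH'/\sqrt M)$, so the mean changes negligibly. Fix $x_0$. Rename the remaining variables $x_j,y_l,z_j$ as $x_1,\dots,x_t$. Then $t>d$, and $t$ is bounded in terms of $d,s,\gamma$. We have two properties.
\begin{enumerate}[(i)]
\item For every cell $(A,B)$ of any $F_i$, other than the distinguished one, there is a variable whose change alters $F_i$ by at most $A/2$ modulo $B$.
\item There are integers $e_j$ with $F_1(x)\equiv e_0+\sum_je_jx_j+O(A_0/H)\pmod{B_0}$. Each residue $v_j=(e_jx_j)[A_0,B_0]$ takes every value with probability $O(1/K)$.
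\end{enumerate}
For cells outside $Z$, (i) follows from Step 2. For cells in $(A_l,B_l)$, use $y_l$ and \eqref{eq:linear}, \eqref{eq:ul}. For cells in $Z'$, use $z_0$. By \eqref{eq:v}, changing $z_0$ alters $F_1$ modulo $B'$ by a multiple of $A_0$ of size at most $B_0/4$, plus an error at most $A'/3$. This suffices for cells below the distinguished one, where $B\mid A_0$, and for cells above it, where $A\ge B_0\ge4A'$.

Property (ii) follows from \eqref{eq:linear} and (W), except for the variables $z_j$. For these, \eqref{eq:v} shows that the residue is $z_j$ or $z_j-1$.

\emph{Step 4: carries and the Cauchy--Schwarz inequality.} Suppose that two integers $y,y'$ differ by at most $A/2$ modulo $B$, and that $\{y/A\}$ and $\{y'/A\}$ lie in the same half of $[0,1)$. Then $y[A,B]=y'[A,B]$. By (i), each factor other than $\varphi$ therefore has the form
\[ \sum_{I\in\{[0,1/2),\,[1/2,1)\}}\mathbf 1_I(\{F_i(x)/A\})\,b_I(x), \]
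where $|b_I|\le1$ and $b_I$ is independent of one of the variables.

By (ii), $F_1(x)[A_0,B_0]=e_0[A_0,B_0]+v_1+\dots+v_t+\kappa(x)$ with a bounded integer
\[ \kappa(x)=\{e_0/A_0\}+\sum_j\{e_jx_j/A_0\}-\{F_1(x)/A_0\}+O(1/H). \]
This integer is determined once each fractional part is located in one of $4t+8$ equal intervals.

Expand the indicators of all these intervals by (F). Then $f$ is a combination, with weight $(\log N)^{O(1)}$, of functions
\[ \e(p(x))\,b_1(x)\cdots b_t(x)\,\varphi(v_0+v_1+\dots+v_t). \]
Here $v_0$ is a constant, $\deg p\le d$, $|b_j|\le1$, and $b_j$ does not depend on $x_j$. Since $t>d$, every monomial of $p$ omits a variable, so the phase can be absorbed into the $b_j$. By (G1), (ii) and (G2), the mean of each such function is $O(\norm\varphi_{U^t})$. Replacing $t$ by its upper bound completes the proof. \qed

\end{document}
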